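\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}
\title{\Large Properly colored cycles in large edge-colored complete graphs: the conjectures of Bollob\'as--Erd\H{o}s and Fujita--Magnant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cycle in an edge-colored graph is properly colored if no two consecutive edges share a color. R.~Li proved a vertex-pancyclicity theorem for edge-colored complete graphs without monochromatic triangles, and deduced that such graphs satisfy a conjecture of Bollob\'as and Erd\H{o}s and a conjecture of Fujita and Magnant. We prove both conjectures for all sufficiently large complete graphs, with no restriction on triangles. The main step shows that if no color occupies much more than half of the edges at any vertex, then a properly colored $2$-factor forces a properly colored Hamilton cycle, unless the coloring is close to degenerate.
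\end{abstract}

\section{Introduction}
Let $G$ be a finite simple graph in which each edge $e$ has a color $col(e)\in\mathbb N$. A subgraph is {\it properly colored} ({\it PC}) if any two adjacent edges in it have different colors. We write $d^c(v)$ for the number of colors at a vertex $v$, and $\delta^c(G)$ for the least of these numbers. The largest number of edges of one color at one vertex is $\Delta^{mon}(G)$. The set of colors on the edges from $v$ to a set $X$ is $col(v,X)$. A {\it $2$-factor} is a spanning $2$-regular subgraph.

Following \cite{LLZ}, a nonempty set $S\subseteq V(G)$ is {\it degenerate} if there is a function $f:S\to\mathbb N$ such that every edge meeting $S$ has color $f(u)$ for one of its ends $u\in S$. The graph is degenerate if $V(G)$ is. R.~Li \cite{Li} proved that an edge-colored $K_n$ ($n\ge4$) without monochromatic triangles has PC cycles of all lengths from $4$ to $n$ through every vertex, unless it has a degenerate set $S\ne V(G)$ or is a $K_5$ made of two monochromatic pentagons. The applications in \cite{Li} are to two conjectures with sharp degree conditions, and we show that for large $n$ neither needs the hypothesis on triangles. Two known examples indicate how much can be expected.

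\begin{exam}[\cite{BE}]\label{ex:two}
Let $n=4k+1$. Color a $2k$-regular graph red and its complement blue. Then $\Delta^{mon}=(n-1)/2$ and $\delta^c=2$, and there is no PC cycle of odd length.
\end{exam}
\begin{exam}[\cite{FM}]\label{ex:tour}
Let $n$ be even. Add to a regular tournament of order $n-1$ a vertex dominated by all the others, and color each arc by its tail. Then $\Delta^{mon}=\delta^c=n/2$, and the new vertex lies on no PC cycle.
\end{exam}

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that the following hold for every edge-colored complete graph $G$ of order $n\ge n_0$.\\
$(a)$ If $\Delta^{mon}(G)<n/2$ and $\delta^c(G)\ge3$, then $G$ has a PC Hamilton cycle.\\
$(b)$ If $\delta^c(G)\ge (n+1)/2$, then every vertex of $G$ lies on PC cycles of all lengths from $3$ to $n$.
\end{theorem}

By the examples, none of the three bounds can be relaxed in general. As in \cite{Li}, the proof treats degenerate colorings separately, but it needs an approximate version of that notion.

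\begin{definition}
A function $f:V(G)\to\mathbb N$ {\it misses} an edge $uv$ if $col(uv)\notin\{f(u),f(v)\}$. A graph of order $n$ is {\it $\rho$-far from degenerate} if every such function misses at least $\rho n^2$ edges.
\end{definition}

\begin{theorem}\label{thm:factor}
For every $\rho>0$ there are $\varepsilon>0$ and $n_0$ with the following property. Let $G$ be an edge-colored $K_n$, $n\ge n_0$, that is $\rho$-far from degenerate and has $\Delta^{mon}(G)\le(1/2+\varepsilon)n$. Then $G$ has a PC Hamilton cycle if and only if it has a PC $2$-factor.
\end{theorem}

Both theorems are proved in Section \ref{sec:proof}. We first compare them with earlier work.

\section{Additional results and analyses}
\begin{conjecture}[Bollob\'as and Erd\H{o}s \cite{BE}]\label{con:BE}
Every edge-colored $K_n$ with $\Delta^{mon}<\lfloor n/2\rfloor$ has a PC Hamilton cycle.
\end{conjecture}
Linear bounds were obtained by Bollob\'as and Erd\H{o}s \cite{BE}, Chen and Daykin \cite{CD}, Shearer \cite{Sh}, and Alon and Gutin \cite{AG}. The best previous result that we know of is due to Lo \cite{Lo}, who showed that $\Delta^{mon}\le(1/2-\varepsilon)n$ suffices for fixed $\varepsilon>0$ and large $n$. Behague, Di Braccio, Granet and Lo \cite{BDGL} extended this asymptotic result to incompatibility systems.

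\begin{conjecture}[Fujita and Magnant \cite{FM}]\label{con:FM}
In an edge-colored $K_n$ with $\delta^c\ge(n+1)/2$, every vertex lies on PC cycles of all lengths from $3$ to $n$.
\end{conjecture}
Fujita and Magnant \cite{FM} proved, under this hypothesis and for $n\ge4$, that every vertex lies on a PC triangle and on a PC quadrangle. We shall use this result. Chen, Huang and Yuan \cite{CHY} proved the conjecture when there is no monochromatic triangle, and Chen and Li \cite{CL} when there are no joint monochromatic triangles. Han, Li and Ning \cite{HLN} recently recorded it as open.

If $\Delta^{mon}(G)<\lfloor n/2\rfloor$, then two colors cannot cover the $n-1$ edges at a vertex, so $\delta^c(G)\ge3$. Theorem \ref{thm:main} therefore gives the following.

\begin{cor}
Conjectures \ref{con:BE} and \ref{con:FM} hold for all sufficiently large $n$.
\end{cor}

We do not settle the conjectures for small $n$, and we do not compute $n_0$. Our results also do not contain Li's theorem, which has no degree condition. Under the hypothesis of Conjecture \ref{con:BE} we obtain a Hamilton cycle, whereas Li obtains all lengths from $4$ to $n$ when monochromatic triangles are absent. Degenerate colorings must be excluded in Theorem \ref{thm:factor}: a regular tournament dominating a directed triangle, colored by tails, has $\Delta^{mon}=n/2+1$ and a PC $2$-factor, but no PC Hamilton cycle.

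Several ideas come from other work. Passing through a PC $2$-factor goes back at least to \cite{BGY} and is used in \cite{Lo}. The matching gadget in Lemma \ref{lem:2factor} is standard; see \cite{GK}. Our classes are a simple form of the robust components of \cite{KLOS,LPY}. Ordered blow-ups of alternating cycles were used in \cite{BJPS} to change the number of cycles in a $2$-factor. Recording obstructions in an abelian group is in the spirit of the divisibility barriers of \cite{KM}.

\section{Preliminaries}
From now on $G$ is an edge-colored $K_n$. We begin with an exact result. Lo \cite{Lo} proved the corresponding statement for $\Delta^{mon}\le(1/2-\varepsilon)n$ and large $n$.

\begin{lemma}\label{lem:2factor}
If $n\ge5$, $\Delta^{mon}(G)<n/2$ and $\delta^c(G)\ge3$, then $G$ has a PC $2$-factor.
\end{lemma}
\begin{proof}
Form a graph $G^*$ as follows. Each vertex $v$ gives a {\it color node} $(v,\alpha)$ for every color $\alpha$ at $v$, and $d^c(v)-2$ {\it dummy nodes} joined to all its color nodes. Each edge $uv$ of color $\alpha$ gives an edge $(u,\alpha)(v,\alpha)$. The order of $G^*$ is even, and a perfect matching of $G^*$ yields a PC $2$-factor of $G$.

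Give each edge $(u,\alpha)(v,\alpha)$ weight $\theta=2/(n-1)$. The total of these weights at a color node, its {\it load}, lies in $[\theta,1]$, and the loads at one vertex sum to $2$. At each color node, divide $1$ minus its load equally among the edges to dummy nodes. Now every node has total weight $1$.

Suppose there is no perfect matching. By the Gallai--Edmonds theorem \cite{LP}, there is a set $S$ such that $G^*-S$ has at least $|S|+2$ factor-critical components. (Such a component has a perfect matching after any one node is deleted.) The total weight from these components to $S$ is at most $|S|$. Let $K_1,\dots,K_r$ be those among them that send weight less than $1$ to $S$, and let $s_1,\dots,s_r$ be these weights. Then
\begin{equation}\label{eq:tutte}
r\ge2\quad\text{and}\quad s_1+\dots+s_r\le r-2 .
\end{equation}
Let $U_i$ be the set of vertices with a color node in $K_i$, and put $k_i=|U_i|$. Since $K_i$ is not a single node, $k_i\ge1$. If $v\in U_i$, then by factor-criticality $K_i$ contains more color nodes than dummy nodes of $v$. Hence weight at least $1$ leaves the set of nodes of $v$ in $K_i$, and at most $\theta(k_i-1)$ of it stays in $K_i$. So
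$$s_i\ge k_i\bigl(1-\theta(k_i-1)\bigr).$$
The right side is concave in $k_i$ and equals $1$ at $k_i=1$ and at $k_i=(n-1)/2$. Thus $k_i\ge n/2$, and $k_i>n/2$ if $s_i=0$.

If $v$ lies in $m\ge2$ of the sets $U_i$, then all its dummy nodes are in $S$. Take one color node of $v$ from each of these $m$ components. Together they send weight at least $\theta$ to the dummy nodes if $m=2$, because $v$ has a third color. If $m\ge3$, they send at least $m-2\ge(m-1)\theta$. Therefore $\sum s_i\ge\theta(\sum k_i-n)$. For $r\ge3$ this exceeds $r-2$. For $r=2$, (\ref{eq:tutte}) gives $s_1=s_2=0$, and then $k_1+k_2>n$. Both are contradictions.
\end{proof}

In the rest of the paper $G$ runs through a sequence of graphs with $n\to\infty$, and all asymptotic notation refers to this sequence. Each assertion is made for large $n$ and can be proved by refuting a sequence of counterexamples, so we pass to subsequences freely. A set is {\it linear} if it has size $\Omega(n)$. Any given set may thus be assumed to be linear or of size $o(n)$.

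We call $G$ {\it balanced} if $\Delta^{mon}(G)\le(1/2+o(1))n$. It is {\it almost degenerate} if some function misses $o(n^2)$ edges, and {\it far from degenerate} if it is $\rho$-far from degenerate for a fixed $\rho>0$. Along a subsequence one of these two holds. We need two known results.

\begin{lemma}[Erd\H{o}s \cite{Er}]\label{lem:Erdos}
Fix $m$ and $t$. Every family of $\Omega(n^m)$ ordered $m$-tuples from a set of size $O(n)$ contains a product $Z_1\times\dots\times Z_m$ of sets of size $t$.
\end{lemma}

\begin{lemma}[\cite{KO,KOT}]\label{lem:oriented}
If $m$ is large, then every oriented graph of order $m$ with all indegrees and outdegrees at least $0.4m$ has a directed Hamilton path from any vertex to any other.
\end{lemma}
Indeed, such a graph is a robust outexpander by \cite[Lemma 13.1]{KO}, and robust outexpanders of linear minimum semidegree are Hamiltonian by \cite{KOT}. The version with prescribed ends follows by contracting them; see \cite[Section 4]{GGKLO}.

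\begin{lemma}\label{lem:almost}
Let $G$ be balanced, and let $f$ miss $o(n^2)$ edges. Define an oriented graph $T$ by $x\to y$ if $col(xy)=f(x)\neq f(y)$. Then all but $o(n^2)$ pairs carry an arc, and $f$ takes each value $o(n)$ times. Moreover, there is a set $V_0$ of $n-o(n)$ vertices such that all indegrees and outdegrees in $T[V_0]$ are $(1/2+o(1))n$.
\end{lemma}
\begin{proof}
At most $(1/2+o(1))n^2$ ordered pairs $(x,y)$ satisfy $col(xy)=f(x)$, and almost every edge supplies one. Hence only $o(n^2)$ edges supply two, and almost all pairs carry an arc. A set on which $f$ is constant spans no arc, so it has size $o(n)$. All outdegrees are at most $(1/2+o(1))n$. So all but $o(n)$ vertices have outdegree $(1/2+o(1))n$ and total degree $n-o(n)$.
\end{proof}

The remaining lemmas concern changes to a $2$-factor. For the rest of this section $G$ is balanced and $F$ is a PC $2$-factor of $G$.

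A {\it port} is a pair $p=(v,e)$, where $e$ is an edge of $F$ at $v$. Its color is $col(p)=col(e)$. Let $\bar p$ be the port at the other end of $e$, and let $p^*$ be the other port at $v$. An edge of $G$ at $v$ {\it fits} $p$ if its color is not $col(p^*)$, that is, if it may replace $e$ at $v$. So an edge that does not fit $p^*$ has color $col(p)$ and fits $p$. Two ports at different vertices are {\it joinable} if the edge between these vertices fits both.

At each vertex, assign every incident edge to a port that it fits, as evenly as possible. Since $G$ is balanced, each port receives $(1/2+o(1))n$ edges. This defines a graph $H$ on the $2n$ ports, with exactly one edge for each edge of $G$. Adjacent ports of $H$ are joinable. Let $D$ be the digraph on the ports in which $p\to q$ if $p\bar q\in E(H)$. Its indegrees and outdegrees are $(1/2+o(1))n$, and $p\to q$ if and only if $\bar q\to\bar p$. For a set $K$ of ports, its {\it conjugate} is $\bar K=\{\bar p:p\in K\}$.

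\begin{lemma}\label{lem:classes}
There are at most four disjoint nonempty sets of ports, called {\it classes}, that cover all but $o(n)$ ports and satisfy the following.\\
$(a)$ If $K$ is a class, then so is $\bar K$, and every port of $K$ has $(1/2-o(1))n$ neighbors in $\bar K$ in the graph $H$.\\
$(b)$ There are constants $c,k_0>0$ such that, for any ports $p,q$ of one class and some $k\le k_0$, there are at least $cn^k$ walks in $D$ from $p$ to $q$ with $k$ inner ports.
\end{lemma}
\begin{proof}
Consider partitions of the ports into linear parts with $o(n^2)$ arcs between different parts. Each part has size at least $(1/2-o(1))n$, so there are at most four. Choose a subsequence and such a partition with as many parts as possible. The conjugates of the parts form another such partition. By maximality, applied to the common refinement, each part differs from the conjugate of a part in $o(n)$ ports. Discarding $o(n)$ pairs $\{p,\bar p\}$ now gives (a). In particular, every port of a class has $(1/2-o(1))n$ in-neighbors and out-neighbors in that class.

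For any set of ports, the numbers of arcs entering and leaving it differ by $o(n^2)$. By maximality, there is therefore a fixed $\delta>0$ such that every split of a class into two sets of size at least $n/10$ has at least $\delta n^2$ arcs in each direction.

Let $p\in K$ and $X_1=N^+_D(p)\cap K$. Obtain $X_{i+1}$ from $X_i$ by adding the ports of $K$ with at least $\delta n/4$ in-neighbors in $X_i$. While $|K\setminus X_i|\ge n/10$, at least $\delta n/2$ ports are added. Once this fails, every port of $K$ has at least $n/3$ in-neighbors in $X_i$. So $X_i=K$ for a bounded $i$. By induction and the pigeonhole principle, there are constants $c_i>0$ such that each port of $X_i$ is reached from $p$ by at least $c_in^k$ walks with $k$ inner ports, for some $k<i$. This proves (b).
\end{proof}

By (a), all but $o(n^2)$ edges of $H$ join conjugate classes. A vertex has {\it type} $\{K,K'\}$ if its ports lie in $K$ and $K'$, where possibly $K=K'$. A type is {\it common} if its vertices form a linear set. All but $o(n)$ vertices have a common type, and every class occurs in one. Since $H$ has an edge for every pair of vertices, any two common types, equal or not, are {\it compatible}: one contains a class whose conjugate lies in the other.

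\begin{lemma}\label{lem:types}
One of the following holds.\\
$(i)$ There are at most three classes, and each is self-conjugate.\\
$(ii)$ There are exactly two classes $P$ and $Q=\bar P$, and $\{P,Q\}$ is the only common type.\\
$(iii)$ The classes are $P$, $Q=\bar P\ne P$, $L=\bar L$ and $M=\bar M$, where possibly $L=M$. The types $\{P,L\}$ and $\{Q,M\}$ are common. If $L\ne M$, no other type is common.
\end{lemma}
\begin{proof}
Recall that every class has at least $(1/2-o(1))n$ ports. If all classes are self-conjugate, then the common types pairwise intersect. Either they are the three pairs from three classes, or they all contain one class, which then has at least $n-o(n)$ ports. Both alternatives give (i).

Now let $Q=\bar P\neq P$. A common type is compatible with itself, so it is a conjugate pair or contains a self-conjugate class. If there were a second pair $P'\ne\bar P'$, then $\{P,Q\}$ and $\{P',\bar P'\}$ would both be common, yet they are incompatible. So all other classes are self-conjugate. If there are none, then (ii) holds.

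Otherwise there are common types $\{P,L\}$ and $\{Q,M\}$ with $L,M$ self-conjugate. This is clear if $\{P,Q\}$ is not common. If it is common, then every common type meets it, so one of the two required types exists, and $|P|=|Q|$ gives the other.

Suppose there is a further class $N$. Then $L=M$, and each of the four classes has $(1/2+o(1))n$ ports. By compatibility with $\{P,L\}$ and $\{Q,L\}$, a common type without $L$ must be $\{P,Q\}$. Hence $\{N,L\}$ is common, and this excludes $\{P,Q\}$. So $|L|\ge n-o(n)$, a contradiction.

Finally let $L\ne M$. The only other types compatible with both $\{P,L\}$ and $\{Q,M\}$ are $\{P,Q\}$ and $\{L,M\}$. As $|P|=|L|+o(n)$, these occur equally often up to $o(n)$. They are incompatible, so neither is common.
\end{proof}

In case (iii), let $A$ and $B$ be the sets of vertices of types $\{P,L\}$ and $\{Q,M\}$.

\begin{lemma}\label{lem:merge}
Let $X$ be the vertex set of some of the cycles of $F$, and suppose that $X$ and $V(G)\setminus X$ are linear. Then $G$ has a PC $2$-factor obtained from $F$ by replacing two or more cycles with one cycle on the union of their vertex sets.
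\end{lemma}
\begin{proof}
The graph $H$ has $\Omega(n^2)$ edges between ports inside and outside $X$, and $p,\bar p$ always lie on the same side. So some class has a linear set of ports on each side. By Lemma \ref{lem:classes}(b), for some fixed $m$ and $j$ there are $\Omega(n^m)$ closed walks $z_1\cdots z_mz_1$ in $D$ with $z_1$ inside $X$ and $z_j$ outside. Discard the $o(n^m)$ walks in which the $F$-edges of two ports meet. Lemma \ref{lem:Erdos} gives a product $Z_1\times\dots\times Z_m$ of the remaining walks, with sets of any fixed size.

Orient the cycles of $F$ and list their edges in order, cycle by cycle. Shrink the sets to size $3m$ so that all their edges are vertex-disjoint and each $Z_i$ consists only of heads or only of tails. Then shrink them to size three so that the edges of each $Z_i$ are consecutive among the $3m$ remaining ones. To do this, scan the list. Whenever three edges of a set not yet served have been passed since the last stop, keep these three and stop.

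Delete the $3m$ edges. For each $i$ modulo $m$, add a perfect matching $E_i$ between the vertices of $Z_i$ and those of $\bar Z_{i+1}$. Any choice gives a PC $2$-factor, and we make the choice with the fewest cycles. Then the edges of $E_i$ lie on one cycle, since otherwise exchanging two partners would merge two cycles.

Consider the three edges of $Z_i$. Either two consecutive ones lie on the same cycle of $F$, or the middle one is the only deleted edge of its cycle. In both cases an intact path of $F$ joins $Z_i$ to $\bar Z_i$. So $E_{i-1}$ and $E_i$ lie on the same new cycle. Thus one cycle contains all new edges, and hence all vertices of the cycles that were cut. These include a cycle inside $X$ and one outside.
\end{proof}

Let $\Gamma$ be the abelian group generated by the classes, subject to the relations $K+\bar K=0$. A list of classes has sum zero exactly when it splits into conjugate pairs.

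A {\it bundle} at a vertex $y$ with {\it value} $K$ is a linear set of ports of $\bar K$, each fitted by the edge from its vertex to $y$. The colors of the bundle are the colors of these edges. The bundle {\it fits} a port at $y$ if all these edges do. Since $G$ is balanced, every port is fitted by some bundle. By Lemma \ref{lem:classes}(a), a port of $K$ is fitted by a bundle of value $K$.

A pair $\{K,K'\}$ of classes is {\it dense} if $\Omega(n^2)$ pairs in $K\times K'$ are joinable. We note that
\begin{equation}\label{eq:dense}
\text{in case (ii), if $G$ is far from degenerate, then $\{P,P\}$ and $\{Q,Q\}$ are dense.}
\end{equation}
Indeed, if $f(x)$ is the color of the $Q$-port of $x$, then an edge missed by $f$ fits the $P$-ports at both ends. The other case is symmetric.

\begin{lemma}\label{lem:repair}
Obtain $F_0$ from $F$ by deleting boundedly many vertices and edges. For each port that keeps its vertex but loses its edge, choose a bundle fitting it, so that two bundles at the same vertex have no common color. Suppose that the sum of their values is a sum of boundedly many terms $K+K'$ (possibly none) with $\{K,K'\}$ dense. Then $G[V(F_0)]$ has a PC $2$-factor.

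It arises from $F_0$ by removing a bounded set $E$ of edges and adding edges that each meet an edge of $E$. The edges of $E$ can be chosen to avoid any given $o(n)$ vertices and to be at pairwise distance $\Omega(n)$ in $F$.
\end{lemma}
\begin{proof}
For each term $K+K'$, choose joinable ports $p\in K$ and $q\in K'$. Remove their $F$-edges and add the edge joining them. Give $\bar p$ and $\bar q$ bundles of values $\bar K$ and $\bar K'$. The values of all bundles now sum to zero, so the bundles split into pairs with conjugate values.

Let $N\subseteq\bar K$ at $y$ and $N'\subseteq K$ at $y'$ be such a pair. By Lemma \ref{lem:classes}(b), for some fixed $m$ there are $\Omega(n^m)$ walks $z_1\cdots z_m$ in $D$ with $\bar z_1\in N$ and $z_m\in N'$. Choose one and remove the $F$-edges of its ports. Join $y$ to $\bar z_1$, each $z_i$ to $\bar z_{i+1}$, and $z_m$ to $y'$.

We make boundedly many choices, each from a positive proportion of all tuples of the relevant length. For a small enough fixed $\eta>0$, we can therefore avoid the given vertices and keep each removed edge at distance at least $\eta n$ in $F$ from all other changes. Every new edge fits the ports that it uses, and two new edges at one vertex have different colors. The result is a PC $2$-factor.
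\end{proof}

\begin{lemma}\label{lem:delete}
Suppose also that $G$ is far from degenerate, and let $v\in V(G)$.\\
$(a)$ For each $y\ne v$ there is a set $Z$ of at most four vertices, with $y\in Z$ and $v\notin Z$, such that $G-Z$ has a PC $2$-factor.\\
$(b)$ If $\delta^c(G)\ge n/3$, then $G-x$ has a PC $2$-factor for some $x\ne v$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:repair}. Deleting a vertex of common type $\{K,K'\}$ contributes $-(K+K')$ to the sum of values. We choose such vertices far in $F$ from $v$, from $y$ and from each other. In case (iii) put $a=P+L$ and $b=Q+M$, so that $2a+2b=0$.

(a) Deleting $y$ leaves two bundles, whose values have some sum $\sigma$. In case (i), $\sigma$ is a sum of at most two common types, because these pairwise intersect and cover the classes. In case (ii), $\sigma\in\{0,2P,2Q\}$ and (\ref{eq:dense}) applies. In case (iii), $\sigma$ is one of
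$$0,\quad a,\quad b,\quad 2P=2a,\quad 2Q=2b,\quad L+M=a+b,\quad Q+L=a+2b,\quad P+M=2a+b,$$
and we delete the corresponding numbers of vertices of $A$ and $B$.

(b) At each vertex, at least $n/3-2$ edges fit both ports. So for every common type $\{K,K'\}$ there is a class $N$ such that $\{K,N\}$ and $\{K',N\}$ are both dense. In case (i), $-(K+K')=(K+N)+(K'+N)$, and in case (ii), $K+K'=0$. In both cases we delete a vertex of this type.

In case (iii), apply the observation to $\{P,L\}$. If $N=Q$, then $-a=L+Q$ comes from a dense pair, and we delete a vertex of $A$. If $N=M$, then $-b=P+M$ does, and we delete a vertex of $B$. Otherwise $N\in\{P,L\}$, so $\{P,L\}$ is dense. By symmetry we may assume that $\{Q,M\}$ is dense too. Then $-a=a+2b$ allows us to delete a vertex of $A$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Theorem \ref{thm:deg} deals with almost degenerate graphs. The other graphs are covered by Theorems \ref{thm:factor} and \ref{thm:far}.

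\begin{theorem}\label{thm:deg}
If $G$ is almost degenerate and $\Delta^{mon}(G)<n/2$, then every vertex lies on PC cycles of all lengths from $5$ to $n$.
\end{theorem}
\begin{proof}
Fix a vertex $v$ and a length $\ell$. We may assume that $\ell$ is constant or tends to infinity. Take $f$, $T$ and $V_0$ from Lemma \ref{lem:almost}. Directed paths of $T$ are PC.

\begin{claim}\label{cl:connect}
Let $X,Y\subseteq V_0$ be linear and let $k\ge2$ be fixed. Then $T[V_0]$ has a directed path of length $k$ from $X$ to $Y$ avoiding any given $o(n)$ vertices.
\end{claim}
\begin{proof}
Delete the given vertices, and shrink $X$ and $Y$ to be disjoint. The vertices of $X$ with no in-neighbor in $X$ span no arc, so there are $o(n)$ of them. By averaging, some vertex of $X$ has at least $(n-|X|)/2-o(n)$ out-neighbors outside $X$. Hence the out-neighborhood of $X$ has size at least $(n+|X|)/2-o(n)$. It meets the in-neighborhood of $Y$, which satisfies the analogous bound. This settles $k=2$. For $k\ge3$, take any directed path of length $k-3$ starting in $X$, and apply the case $k=2$ to the out-neighborhood of its end.
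\end{proof}

For $y\in V(G)$, let $\In(y)=\{x\in V_0-y: col(xy)=f(x)\}$, and let $\Out(y)$ be the rest of $V_0-y$. Each color occurs on only $o(n)$ edges from $y$ to $\In(y)$. Partition $V(G)$ as follows:
\begin{itemize}
\item $W$ consists of the vertices $y$ with $|\Out(y)|\le n/10$;
\item $S$ consists of the vertices $y\notin W$ at which one color occurs on all but at most $n/100$ of the edges to $\Out(y)$;
\item $U$ consists of the remaining vertices.
\end{itemize}
We have $V_0\subseteq S$, the color in question being $f(y)$. For $y\in S\setminus V_0$, redefine $f(y)$ to be that color. Since $\Delta^{mon}(G)<n/2$, every $y\in S\cup W$ has $|\In(y)|\ge0.4n$.

Call an edge {\it free} if it meets $S$, avoids $U$, and does not have color $f(x)$ for any end $x\in S$. The number of free edges is at least
\begin{equation}\label{eq:free}
\binom{|S|}{2}+|S||W|-|S|\,\frac{n-1}{2}=\frac{|S|\,(|W|-|U|)}{2}.
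\end{equation}
Each vertex meets at most $n/10+o(n)$ free edges.

An {\it entry} (respectively, {\it exit}) at an end $y$ of a PC path is a set of at least $n/100$ vertices of $\In(y)$ (respectively, $\Out(y)$) whose edges to $y$ differ in color from the path edge at $y$. A {\it passage} is a PC path with an entry at one end and an exit at the other. A {\it reverser} is a PC path with an exit at each end. For a one-vertex path, we require the two sets to be joined to it in disjoint sets of colors. Vertices of $S$ and free edges meeting $W$ are passages. Vertices of $U$ and free edges inside $S$ are reversers.

{\it Suppose that $\ell$ is constant.} If $\Out(v)$ is linear, choose $z\in V_0-v$ such that $X=\{x\in\Out(v):col(vx)\ne col(vz)\}$ is linear. (Of two vertices joined to $v$ in different colors, one will do.) Claim \ref{cl:connect} gives a directed path of length $\ell-3$, avoiding $v$ and $z$, from $X$ to an in-neighbor $z'$ of $z$ with $f(z')\ne col(zv)$. With $z$ and $v$ it forms a PC cycle of length $\ell$.

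If $|\Out(v)|=o(n)$, then $v\in W$. There is a reverser $R$ with one or two vertices: if $U=\emptyset$, then by (\ref{eq:free}) not all free edges meet $W$. Choose $x'\in\In(v)$ in one exit of $R$. Starting in the other exit, choose greedily a directed path of length $\ell-3-|R|$ inside $\In(v)$ that avoids $R$ and all vertices with $f$-value $f(x')$. Joining its end and $x'$ to $v$ completes a PC cycle of length $\ell$.

{\it Suppose that $\ell\to\infty$.} By (\ref{eq:free}) and the bound on free degrees, a greedy choice gives a matching of $\max\{|W|-|U|,0\}$ free edges. Its edges meeting $W$ are passages. Its other edges and the vertices of $U$ are reversers, and these are at least as numerous as the unmatched vertices of $W$. Pair each reverser with a different vertex $y$, using all unmatched vertices of $W$ and then unused vertices of $V_0$. A directed path of length $2$ from an exit of the reverser to $\In(y)$ joins the two into a passage with its entry at $y$. By Claim \ref{cl:connect}, these paths can be chosen disjoint from everything else. The vertices of $(V(G)\setminus V_0)\cup\{v\}$ that are still uncovered lie in $S$ and are passages themselves. We have covered this set by $o(n)$ disjoint passages of bounded order.

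If $\ell\le n/2$, let $\Pi$ be the passage containing $v$. Otherwise use Claim \ref{cl:connect} to join all the passages, exit to entry, into one passage $\Pi$ of order $o(n)$. Choose distinct vertices $x,x'$ outside $\Pi$ in its exit and its entry, respectively. Extend $\{x,x'\}$ at random to a set $Y\subseteq V_0\setminus V(\Pi)$ of size $\ell-|\Pi|$. By Hoeffding's inequality, with high probability all indegrees and outdegrees in $T[Y]$ are at least $0.4|Y|$. The Hamilton path of $T[Y]$ from $x$ to $x'$ given by Lemma \ref{lem:oriented} closes $\Pi$ to a PC cycle of length $\ell$.
\end{proof}

\setcounter{claim}{0}
\begin{proof}[\bf Proof of Theorem \ref{thm:factor}]
A sequence of counterexamples with $\varepsilon\to0$ and $n\to\infty$ is balanced and far from degenerate. Let $F$ be a PC $2$-factor with the fewest cycles. By Lemma \ref{lem:merge}, one cycle $C_0$ has $n-o(n)$ vertices. Let $C$ be another cycle of $F$.

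\begin{claim}\label{cl:nocut}
There is no nonempty set of at most four edges of $C$ whose deletion, with some choice of bundles, satisfies the hypothesis of Lemma \ref{lem:repair}.
\end{claim}
\begin{proof}
Otherwise apply the lemma with $E\subseteq E(C_0)$. Then $C$ and $C_0$ are replaced by boundedly many cycles. Each contains a component of $C_0-E$, and so has linear order. Repeated use of Lemma \ref{lem:merge} in $G[V(C)\cup V(C_0)]$ merges them into one cycle, contrary to the choice of $F$.
\end{proof}

We next choose bundles on $C$. Let $y\in V(C)$, and let $X,Y$ be linear sets that together contain all but $o(n)$ vertices. Then $\Omega(n^2)$ pairs $(x,x')\in X\times Y$ have $col(yx)\ne col(yx')$, since otherwise one color would occur on almost all edges at $y$. Splitting the colors at random into two groups, we find linear sets $X'\subseteq X$ and $Y'\subseteq Y$ with $col(y,X')\cap col(y,Y')=\emptyset$. By the pigeonhole principle, they yield two bundles at $y$ with no common color. Shrink each bundle so that it either uses only one color of $F$ at $y$, or avoids both. The two bundles can then be given to the two ports at $y$ so that each fits its port. The implied constants depend only on lower bounds for $|X|/n$ and $|Y|/n$.

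Do this at every vertex of $C$. The {\it charge} of an edge of $C$ is the sum of the values at its two ports. By Claim \ref{cl:nocut}, no nonempty set of at most four edges has total charge zero. We now follow the cases of Lemma \ref{lem:types}.

In cases (i) and (ii) take $X=Y=V(G)-y$. In case (i), the charges lie in a vector space of dimension at most $2$ over $\mathbb F_2$. So among any three edges, some nonempty subset has total charge zero. In case (ii), each charge is $0$, $2P$ or $2Q$, and by (\ref{eq:dense}) a single edge contradicts Claim \ref{cl:nocut}.

So case (iii) holds. Let $X$ be the set of vertices $x$ such that $xy$ fits a port of $x$ in $P\cup L$, and define $Y$ in the same way with $Q\cup M$. Then $A-y\subseteq X$ and $B-y\subseteq Y$, and $X\cup Y$ contains almost all vertices. Thus each vertex of $C$ has a {\it first} bundle of value $Q$ or $L$ and a {\it second} bundle of value $P$ or $M$. We name each edge of $C$ by its two values. If $L=M$, we still write $L$ for first bundles and $M$ for second ones. The setting is symmetric under exchanging $P$ with $Q$, $L$ with $M$, $A$ with $B$, and first with second.

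An edge is {\it mixed} if it has one first and one second bundle. As no charge is zero, the mixed edges are $QM$, $LP$ or $LM$. The edges with two first bundles are $QQ$ or $QL$. Those with two second bundles are $PP$ or $PM$. The last two kinds are equally numerous.

\begin{claim}\label{cl:patterns}
Up to symmetry, one of the following holds.\\
$(a)$ All edges of $C$ are mixed, and all but at most one are $QM$.\\
$(b)$ $C$ is a triangle whose edges are $QQ$, $PM$ and one of $LP,LM$.
\end{claim}
\begin{proof}
If all edges are mixed, then (a) follows from $|C|\ge3$ and
$$2\,LM=QM+LP+LM=2\,QM+2\,LP=0 .$$
Otherwise the relations
$$QQ+PP=QQ+2\,PM=2\,QL+PP=2\,QL+2\,PM=0$$
show that exactly two edges are not mixed. So a mixed edge exists. The two edges are not $QL$ and $PM$, because
$$QM+PM=LP+QL=LM+QL+PM=0 .$$
By symmetry they are $QQ$ and $PM$. Then no edge is $QM$. There is only one mixed edge, because $2\,LM=QQ+2\,LP=QQ+PM+LP+LM=0$.
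\end{proof}

{\it Suppose that Claim \ref{cl:patterns}(a) holds.} Take an edge $e$ named $QM$, and let $p=(w,e)$ be its port with value $M$. Let $e'$ be the edge of $p^*$. The other end of $e'$ has value $M$ or $P$, and in the latter case $e'$ is the exceptional edge. We show that almost all $M$-ports of vertices of $B$ have color $col(e)$.

Assume first that a linear set of edges from $w$ to $B$ fit $Q$-ports. This gives a bundle of value $P$ at $w$ that either avoids $col(e')$ or has only that color. In the first case it fits $p$ and makes the charge of $e$ zero. In the second case it fits $p^*$ and shares no color with the bundle of $p$. Giving it to $p^*$ turns $e'$ into $PM$ or $PP$, which is cancelled by one or two edges $QM$, respectively. Each outcome contradicts Claim \ref{cl:nocut}.

Hence, for almost all $x\in B$, the edge $wx$ has the color of the $M$-port of $x$. If a linear set of these edges avoided $col(e)$, they would give a bundle of value $M$ fitting $p^*$. This turns $e'$ into $MM$, or into $PM$ when $e'$ is exceptional. The former has charge zero. The latter is cancelled by an edge $QM$ not incident with $w$. Both contradict Claim \ref{cl:nocut}.

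So almost all $M$-ports of vertices of $B$ have color $col(e)$. But $C$ has two adjacent edges named $QM$, and their colors differ, a contradiction.

{\it Suppose that Claim \ref{cl:patterns}(b) holds.} Write $C=uvwu$, where $uv$ is $QQ$ and $uw$ is $PM$. Either $vw$ or the whole triangle has charge $L+M$, so $L\ne M$. Thus almost all vertices lie in $A\cup B$. Whether $vw$ is $LP$ or $LM$, each of
$$P+L,\quad Q+L,\quad P+M,\quad Q+M$$
is the total charge of some set of edges of $C$. By Claim \ref{cl:nocut}, none of the four corresponding pairs is dense.

Almost all edges of $H$ inside $A$ join two $L$-ports. Since $\{P,L\}$ is not dense, almost all of them fit neither $P$-port, and so have the color of both $L$-ports. Hence almost all $L$-ports have one color $\alpha$. Likewise almost all $M$-ports have one color $\beta$. Almost all edges of $H$ between $A$ and $B$ join a $P$-port to a $Q$-port. Since $\{Q,L\}$ and $\{P,M\}$ are not dense, almost all $P$-ports and $Q$-ports have one color $\gamma$. Clearly $\gamma\notin\{\alpha,\beta\}$.

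If a linear set of edges of a bundle differ in color from the ports that they fit, then they also fit the other ports of the same vertices. We may then {\it switch} the value of the bundle between $Q$ and $L$, or between $P$ and $M$. Otherwise we may shrink the bundle so that it has only the color of its ports. A switch at an end of $uv$ or $uw$ would give a pattern not allowed by Claim \ref{cl:patterns}. So the first bundles at $u$ and $v$ have color $\gamma$. Of the second bundles at $u$ and $w$, the one of value $P$ has color $\gamma$ and the one of value $M$ has color $\beta$. The two bundles at $u$ share no color, so $u$ has the bundle of value $M$ and $w$ has the one of value $P$.

The first bundle at $u$ fits $(u,uv)$, so $\gamma\ne col(uw)$. Hence the second bundle at $w$ also fits $(w,vw)$. If the second bundle at $v$ has value $P$, or can be switched to it, then $uv$ and $vw$ can be cut as $QQ$ and $PP$. So this bundle has value $M$ and color $\beta$. There are two possibilities.
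\begin{itemize}
\item If $\beta\ne col(uw)$, then the second bundle at $u$ fits $(u,uv)$. We cut $uv$ and $vw$ as $QM$ and $PM$, keeping both bundles at $v$.
\item If $\beta=col(uw)$, then $\beta\ne col(vw)$, and the second bundle at $v$ fits $(v,uv)$. We cut $uv$ and $uw$ as $QM$ and $PM$, keeping both bundles at $u$.
\end{itemize}
In each case the total charge is zero, contrary to Claim \ref{cl:nocut}.
\end{proof}

\begin{theorem}\label{thm:far}
If $G$ is far from degenerate and $\delta^c(G)\ge(n+1)/2$, then every vertex lies on PC cycles of all lengths from $5$ to $n$.
\end{theorem}
\begin{proof}
Note that $\Delta^{mon}(G)\le n-\delta^c(G)<n/2$. Fix a vertex $v$ and a length $\ell$. For each vertex $x$, let $R(x)$ contain one neighbor of $x$ in each color at $x$. We regard $R(x)$ as the out-neighborhood of $x$ in a digraph, whose outdegrees thus exceed $n/2$.

{\it Suppose that $\ell$ is constant}, and that no PC cycle of length $\ell$ contains $v$. Let $N_1$ be the set of $x\in R(v)$ such that $col(vx)$ occurs at most $\sqrt n$ times at $v$. Then $|N_1|\ge n/2-\sqrt n$. Let $N_k$ be the set of ends of PC paths of length $k$ that start at $v$ and have their second vertex in $N_1$. If $y\in N_k$ and $k\le\ell$, then all but $O(1)$ vertices of $R(y)$ lie in $N_{k+1}$. Put $g(w)=col(vw)$. Trying to close a path of length $\ell-2$ through one more vertex $w$ shows that
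\begin{equation}\label{eq:follow}
\text{if $y\in N_{\ell-2}$, then $col(yw)=g(w)$ for all but $O(\sqrt n)$ vertices $w\in R(y)$.}
\end{equation}

Call a pair {\it mutual} if it carries both arcs. Suppose that $\Omega(n^2)$ mutual pairs meet $N_j$, where $j\in\{1,2\}$. These pairs contain a graph $J$ of linear minimum degree. Since $J$ has a vertex in $N_j$, it has a linear set of vertices in each of $N_{j+1},\dots,N_{\ell-2}$. By (\ref{eq:follow}), $\Omega(n^2)$ mutual pairs $yw$ have color $g(w)$. But each $w$ has at most one $y\in R(w)$ with $col(yw)=g(w)$. Hence only $o(n^2)$ mutual pairs meet $N_1\cup N_2$.

Write $|N_1\cup N_2|=tn$. Only $O(n)$ arcs go from $N_1$ to the outside of $N_1\cup N_2$. Counting the arcs with tail in $N_1\cup N_2$ gives
$$\frac t2\le \frac{t^2}2+\Bigl(t-\frac12\Bigr)(1-t)+o(1),$$
that is, $(1-t)^2=o(1)$. So there are $o(n^2)$ mutual pairs altogether, and therefore all but $o(n^2)$ pairs carry an arc. For $k\le\ell$, the set $N_k\setminus N_{k+1}$ spans $O(n)$ arcs, so it has size $o(n)$. It follows that $|N_{\ell-2}|=n-o(n)$. By (\ref{eq:follow}), $g$ misses $o(n^2)$ edges, a contradiction.

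{\it Suppose that $\ell\to\infty$.} Put $\varepsilon=\ell^{-1/3}$ and $m=\min\{n,\ell+\lceil20\varepsilon\ell\rceil\}$. Let $f_0(x)$ be a most frequent color at $x$ in $G$. Let $X$ be a random set of $m$ vertices containing $v$. With high probability the following hold:
\begin{itemize}
\item for every $x\in X$ and every color, its degree at $x$ in $G[X]$ is within $\varepsilon m$ of $m/n$ times its degree at $x$ in $G$;
\item $\delta^c(G[X])\ge0.4m$;
\item $f_0$ misses $\Omega(m^2)$ edges of $G[X]$.
\end{itemize}
For the first property, order the neighbors of $x$ by color and apply Hoeffding's inequality to $O(1/\varepsilon)$ evenly spaced initial segments. For the second, apply it to $R(x)$. The failure probability for a given $x\in X$ is $\exp(-\Omega(\ell^{1/3}))$, which allows a union bound over $X$. The third property follows from Chebyshev's inequality. Fix such a set $X$.

Then $\Delta^{mon}(G[X])\le(1/2+\varepsilon)m$. Also $G[X]$ is far from degenerate. Indeed, suppose that $f$ misses $o(m^2)$ of its edges. By Lemma \ref{lem:almost}, at almost every $x\in X$ the color $f(x)$ has degree $(1/2+o(1))m$ and every other color has degree $o(m)$. The first property gives $f(x)=f_0(x)$ at these vertices, contrary to the third. Adding or deleting $o(m)$ vertices, with edges of new and distinct colors at added vertices, keeps the graph balanced and far from degenerate.

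We claim that $G[Y]$ has a PC $2$-factor for some $Y\subseteq X$ with $v\in Y$ and $|Y|\ge\ell$. If $m=n$, this is Lemma \ref{lem:2factor}. Otherwise add $k=\lceil3\varepsilon m\rceil$ new vertices to $G[X]$, and give all new edges new and distinct colors. The resulting graph has a PC $2$-factor by Lemma \ref{lem:2factor}. Remove the new vertices one at a time by Lemma \ref{lem:delete}(a), keeping $v$ and keeping a PC $2$-factor. At most $3k\le m-\ell$ vertices of $X$ are lost, which proves the claim.

Choose $Y$ as small as possible. Since $|X\setminus Y|=o(m)$, Lemma \ref{lem:delete}(b) applies to $G[Y]$ and shows that $|Y|=\ell$. By Theorem \ref{thm:factor}, $G[Y]$ has a PC Hamilton cycle.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Suppose that there are arbitrarily large counterexamples, and pass to a sequence that is almost degenerate or far from degenerate. In both (a) and (b) we have $\Delta^{mon}(G)<n/2$. Part (a) follows from Theorem \ref{thm:deg} in the first case, and from Lemma \ref{lem:2factor} and Theorem \ref{thm:factor} in the second. In part (b), the lengths $3$ and $4$ are given by Fujita and Magnant \cite{FM}, and the other lengths by Theorems \ref{thm:deg} and \ref{thm:far}.
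\end{proof}

\end{document}
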